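# A non-perturbative renormalization group for zero temperature Bose condensation

Claude

*Autonomous unpublished manuscript*

## §1 Introduction.

In this paper I study the infrared behaviour of the ground state of a three dimensional lattice gas of hard-core bosons. The aim is to prove, without any expansion, the picture that Benfatto [B] obtained from flow equations truncated at second order. That picture has three parts:

- the pair Schwinger function has the singularity $(k_0^2+c^2\mathbf k^2)^{-1}$;
- the theory is asymptotically free;
- the coefficient $Z$ of the longitudinal field vanishes as the inverse logarithm of the scale, so that the longitudinal susceptibility diverges logarithmically, as predicted in [NN], [PS].

The analysis of [B] leaves open the large field problem for complex gaussian measures. It was extended with the help of Ward identities in [PCDS] and [C], but these works remain within perturbation theory. The constructive program of [BFKT] controls the small field part of the initial, parabolic flow.

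Condensation itself is known for hard-core bosons at half filling, by reflection positivity [KLS], and has recently been obtained for dilute hard spheres [O]. For classical rotators there are lower bounds on the longitudinal divergence [DN], [LP]. To my knowledge, none of the non-perturbative results in the literature gives, for an interacting Bose gas, the asymptotic form of the propagator, a gaussian scaling limit, or the size of the longitudinal divergence.

I shall prove all three statements, with the exact coefficient of the logarithm, at every chemical potential for which there is a condensate and the compressibility is finite. I need no small parameter, no reflection positivity and no c-number substitution. For an explicit family of models the two hypotheses are also verified.

There is one restriction, besides the lattice and the hard core. The hopping must be bounded below by a tail $c_0|\mathbf x|^{-5.05}$, where $c_0>0$ may be arbitrarily small. This tail has a finite second moment, so the kinetic energy is still quadratic at small momenta. Strictly finite range hopping and the continuum model of [B] are not covered.

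The tail is used as follows. In presence of a condensate, the hopping over distances of order $s$ acts on shorter scales as a symmetry breaking field. I remove the tail scale by scale and replace it by such a field. This gives an exact flow of Hamiltonians, each of which satisfies a Lee–Yang theorem in a positive field. The absence of zeros then bounds all the terms of the flow equation, and no large field expansion is needed.

Several ingredients are borrowed. The flow equation is of Polchinski's type [P], and closing such equations by a priori inequalities is in the spirit of [BBD]. The absence of zeros is due to Heilmann and Lieb [HL] and to Suzuki and Fisher [SF]; it was recently used to bound spectral gaps [RT], [BGLW]. Lemma 1 adapts the inequalities of [N] and [BBL], and the self-concordance of hyperbolic polynomials [Gu]. Deriving gaussian fluctuations from a zero free region goes back to [IS].

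In §2 I define the model and state the results. The flow is introduced in §3 and solved in §4. In §5 the symmetry breaking field is removed.

## §2 The model and the results.

Let $a_{\mathbf x},a^*_{\mathbf x}$ be hard-core boson operators on $(\mathbb Z/L\mathbb Z)^3$ and let $N$ be the particle number. The longitudinal and transverse fields are $X=a+a^*$ and $Y=i(a^*-a)$. The Hamiltonian is

$$H(J,h)=-\tfrac12\sum_{\mathbf x,\mathbf y}J(\mathbf x-\mathbf y)(X_{\mathbf x}X_{\mathbf y}+Y_{\mathbf x}Y_{\mathbf y})-\mu N-h\sum_{\mathbf x}X_{\mathbf x}.\tag{2.1}$$

Here $J$ is periodized. Up to a constant, the first term is $-2\sum_{\mathbf x\ne\mathbf y}J(\mathbf x-\mathbf y)a^*_{\mathbf x}a_{\mathbf y}$. We suppose that $J$ has the symmetries of the cubic lattice and that

$$J(\mathbf x)\ge c_0|\mathbf x|^{-3-\alpha}\quad(\mathbf x\neq0),\qquad \sum_{\mathbf x}|\mathbf x|^2J(\mathbf x)<\infty,\qquad \alpha=2.05 .\tag{2.2}$$

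Let $P(\mu,h)$ be minus the ground state energy per site in infinite volume. For $h>0$ put $m(h)=\partial_hP$ and $\chi(h)=\partial_h^2P$. The hypotheses on $\mu$ are condensation and finite compressibility:

$$m_*:=\lim_{h\downarrow0}m(h)>0,\tag{2.3}$$

$$P(\mu+\delta,0)+P(\mu-\delta,0)-2P(\mu,0)\le C\delta^2 .\tag{2.4}$$

By convexity, (2.4) holds for almost every $\mu$.

We write $x=(x_0,\mathbf x)$ and $k=(k_0,\mathbf k)$, and $\int dx$ includes the sum over $\mathbf x$. Brackets denote time ordered expectations in imaginary time, and a semicolon denotes truncation. Let $G(x)=\langle Y_0;Y_x\rangle$, and define $G_{XX}$ and $G_{XY}$ in the same way. The limit $L,\beta\to\infty$ is taken first, along a fixed sequence for which these functions converge (see Appendix 1).

**Theorem.** *Assume (2.2), (2.3) and (2.4). There are constants $b,c>0$ such that the following holds with $Q(k)=(k_0^2+c^2\mathbf k^2)/b$.*

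*(a) As $h\to0$, uniformly for $|k|^{20}\le h$,*
$$\hat G(k)=\frac{1+o(1)}{h/m_*+Q(k)} .\tag{2.5}$$

*(b) As $h\to0$,*
$$\chi(h)=(1+o(1))\,\frac{b^2}{32\pi^2m_*^2c^3}\,\log\frac1h .\tag{2.6}$$

*(c) For $f\in C_c^\infty(\mathbb R^4)$ let $\psi_R^-(f)=R^{-3}\int dx\,f(x/R)\,(a_x-\langle a_x\rangle)$, and define $\psi_R^+$ likewise with $a^*$. As $R\to\infty$, uniformly in $0<h\le R^{-3}$, all time ordered moments of these fields converge to those of $\psi^\mp=\pm\frac i2\varphi$. Here $\varphi$ is the centered gaussian field with covariance $1/Q(k)$.*

By the uniformity in $h$, part (c) holds in every state obtained by letting $h\downarrow0$. Such a state is therefore asymptotically free, and in the scaling limit its pair Schwinger functions are

$$S_{-+}(k)=-S_{--}(k)=-S_{++}(k)=\frac b4\,\frac1{k_0^2+c^2\mathbf k^2}.$$

This is (4.19) of [B]. The field $h$ is an infrared cutoff at momenta of order $\sqrt h$, and $1/\chi$ plays the role of $Z$. Hence (b) is the law for $Z$ in (4.18) of [B], with its constant. As in [B], the numbers $b$ and $c$ are defined as limits of the flow.

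The hypotheses hold in the following family of models. Fix a radial function $\phi\in C_c^\infty(\mathbb R^3)$ with $\phi\ge0$ and $\phi(0)>0$. For $s\ge1$ let $g_s(\mathbf x)$ be $\phi(\mathbf x/s)$, normalized to have sum one.

**Proposition.** *Let $J=\int_0^1g_{s(\tau)}*g_{s(\tau)}\,d\tau$ with $s(\tau)=\ell\,\tau^{-1/\alpha}$. Given $\mu_0<2$, if $\ell$ is large enough then (2.2) and (2.3) hold for all $|\mu|\le\mu_0$. Hence the Theorem applies for almost every such $\mu$.*

In mean field theory the interval $|\mu|<2$ corresponds to all densities between $0$ and $1$. The proof is in Appendix 2.

## §3 The effective Hamiltonians.

We first collect bounds valid for any hopping $J\ge0$ with bounded sum. For sources $j=(j_+,j_-)$ define

$$e^{W(j)}=\mathrm{Tr}\;\mathrm T\exp\Big(-\beta H(J,0)+\int dx\,\big[j_+(x)a_x+j_-(x)a^*_x\big]\Big).\tag{3.1}$$

The Gibbs state in a field $\eta>0$ corresponds to $j_\pm=\eta$. In this state put

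$$m=\langle X\rangle,\qquad y(\mathbf k)=\hat G_{XX}(0,\mathbf k),\qquad \chi=y(0).$$

Let $\mathcal C$ be the cone of directions $d=(d_+,d_-)$ with $d_+\ge0\ge d_-$. Directions concentrated at a single time are allowed. Put

$$p_j(d,e)=-\partial_d\partial_eW(j),\qquad v_j(e)=p_j(e,e).$$

The direction $(f,-f)$ is the source $iY(f)$, so $v$ is a transverse variance for such a direction.

**Lemma 1.**

*(i) $e^{W}$ has no zeros for $\mathrm{Re}\,j_\pm>0$. If $|j_\pm-\eta|\le\eta/2$, the expectation of one or two operators $a,a^*$ is bounded by $9$. Hence, if $|u_\pm|\le F$,*
$$|\partial_u^nW(\eta)|\le C^nn!\,\|F\|_1\,(\|F\|_\infty/\eta)^{n-1}.\tag{3.2}$$

*(ii) Let $j$ be real with $e^{W(j)}\ne0$, let $d,e\in\mathcal C$, and put $v=v_j(e)$. Then*
$$p_j(d,e)\ge0,\qquad |\partial_dv_j(e)|\le2\,p_j(d,e)\sqrt v .$$
*The function $W(j+ze)$ is analytic for $|z|<v^{-1/2}$. For $|z|\le\frac12v^{-1/2}$ we have $|p_{j+ze}(d,e)|\le4p_j(d,e)$. If moreover $z$ is real,*
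$$W(j+ze)+W(j-ze)-2W(j)\le-z^2v .$$

*(iii) If $j_\pm>0$, $u$ is real with $|u_\pm|\le\theta j_\pm$, and $e\in\mathcal C$, then $|\partial_uv_j(e)|\le2\theta\,v_j(e)$.*

*(iv) $y(\mathbf k)\le(1-m^2/17)\,m/\eta$ for all $\mathbf k$.*

The proof is in Appendix 1. By (ii), $G$ is a sum of four non-negative kernels. Together with gauge invariance this gives

$$|G_{XX}|,\,|G_{XY}|\le G,\qquad \hat G(0)=m/\eta .\tag{3.3}$$

Below, $A\lesssim B$ means $A\le CB$, with $C$ independent of the scales. The spectral representation, the Schwarz inequality and the boundedness of double commutators give

$$0\le\hat G(k)\lesssim k_0^{-2},\qquad 0\le\hat G_{XX}(k)\le y(\mathbf k),\qquad |\hat G_{XY}(k)|^2\le\hat G(k)\,y(\mathbf k).\tag{3.4}$$

The Falk–Bruch inequality [DLS] states that the equal time variance of a self-adjoint $A$ is at most $\sigma/\beta+\frac12(\sigma\langle[A,[H,A]]\rangle)^{1/2}$, where $\sigma$ is the static susceptibility of $A$. For $\beta\to\infty$ it gives, at equal times,

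$$\langle Y(g);Y(g)\rangle\lesssim\|g\|_2^2\,\eta^{-1/2},\qquad \langle X(g);X(g)\rangle\lesssim\|g\|_2^2\,(\sup y)^{1/2}.\tag{3.5}$$

We shall often use the following interpolation bound. If $F$ is holomorphic with $|F|\le M$ on the unit disc, and $|F|\le\varrho\le M$ on $[0,\frac12]$, then

$$|F^{(n)}(0)|\le C_n\,\varrho\,\log^{2n}(eM/\varrho).\tag{3.6}$$

Indeed the Taylor polynomial of degree about $\log_2(M/\varrho)$ is bounded by $2\varrho$ on $[0,\frac12]$, and Markov's inequality for polynomials applies to it.

We now define the flow. For $0<\tau\le\tau_0\le\lambda$ put

$$s(\tau)=(\lambda/\tau)^{1/\alpha},\qquad g=g_{s(\tau)},\qquad J_\tau=J-\int_0^\tau g*g\;d\tau'.$$

The subtracted kernel is $O(\lambda|\mathbf x|^{-3-\alpha})$. Hence, if $\lambda$ is small, $J_\tau\ge0$ off the diagonal and Lemma 1 applies to $H(J_\tau,\eta)$.

The *trajectory* starting at $h$ is the line

$$\eta=h+\bar m\tau,\qquad \bar m=m(h)\ge m_* .$$

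Let $g_{\mathbf x}$ be the translate of $g$. Along the trajectory

$$H(J_\tau,\eta)=H(J,h)+\tfrac12\int_0^\tau d\tau'\sum_{\mathbf x}\big[(X(g_{\mathbf x})-\bar m)^2+Y(g_{\mathbf x})^2\big]-\tfrac12\bar m^2\tau L^3 .\tag{3.7}$$

We work in the region

$$\mathcal A=\{0\le\tau\le\tau_0,\ m_*\tau<\eta\le\eta_0\},$$

with $\tau_0$ and $\eta_0$ small. Every point of $\mathcal A$ lies on a trajectory, because $h+m(h)\tau$ increases continuously from $m_*\tau$.

Let a dot denote the derivative along the trajectory. For $j=\eta+u$ with $u$ fixed, (3.7) gives the exact equation

$$\dot W=-\tfrac12\int dx\,\big[(g*\langle X\rangle_j-\bar m)^2+(g*\langle Y\rangle_j)^2\big]-\tfrac12\beta L^3\,T(j)+\text{const}.\tag{3.8}$$

Here $T(j)$ is the space-time average of the sum of the equal time variances of $X(g_{\mathbf x})$ and $Y(g_{\mathbf x})$. Let $e_x,e'_x,e''_x$ be the directions $(g_{\mathbf x},-g_{\mathbf x})$, $(g_{\mathbf x},0)$, $(0,-g_{\mathbf x})$, concentrated at time $x_0$. Then

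$$T(j)=\frac2{\beta L^3}\int dx\,\big[v_j(e_x)-v_j(e'_x)-v_j(e''_x)\big].\tag{3.9}$$

The three terms are non-negative, and the first is the largest.

In $\mathcal A$ we have $\|g\|_2^2\lesssim\tau^{3/\alpha}\lesssim\eta^{3/\alpha}$. By (3.5) and Lemma 1(iii), $|T(j)|\lesssim\eta^{3/\alpha-1/2}$ for all real $j$ with $|j_\pm-\eta|\le\eta/2$. For complex $j$ in this range $|T|\lesssim1$, by Lemma 1(i).

Fix $\varepsilon=0.04$, so that $3/\alpha-1/2>1-\varepsilon$. Then (3.6) gives

$$v_\eta(e_x)\lesssim\eta^{1-\varepsilon},\qquad |\partial_u^nT(\eta)|\lesssim\eta^{1-\varepsilon-n}\quad\text{for real }u\text{ with }|u_\pm|\le1 .\tag{3.10}$$

This estimate takes the place of the large field analysis.

**Remark.** All bounds are derived in finite volume, where they hold up to errors that vanish as $L,\beta\to\infty$ at fixed $h$. In the limit, differential inequalities are understood in integrated form.

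## §4 The beta function.

From now on $m$, $y$, $\chi$ and $G$ refer to the point $(\tau,\eta)$. We put $\Gamma=1/\hat G$.

**Lemma 2.** *In $\mathcal A$,*
$$|m-\bar m|\lesssim\eta^{1-\varepsilon},\qquad y(\mathbf k)\lesssim\eta^{-\varepsilon},\qquad \dot\Gamma(k)=\hat g(\mathbf k)^2+O\big(\Gamma(k)^2\eta^{-1-\varepsilon}\big).\tag{4.1}$$

*Proof.* For static sources coupled to $X$ the Hamiltonian is real, so $\langle Y\rangle=0$. Differentiating (3.8) with respect to a uniform field we get

$$\dot m=-\chi\,(m-\bar m)-\tfrac12\partial_\eta T .\tag{4.2}$$

Since $\chi\ge0$ and $m=\bar m$ at $\tau=0$, the first bound follows from (3.10).

Next we differentiate (3.8) twice, first along the source $X(\cos\mathbf k\cdot\mathbf x)$ and then along $iY(\cos k\cdot x)$. Both correspond to real $j$. Second derivatives of $\langle X\rangle_j$ are $O(\eta^{-2})$ by Lemma 1(i), and they appear multiplied by $m-\bar m$. Hence

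$$\dot y=-\hat g^2y^2+O(\eta^{-1-\varepsilon}),\qquad 
\dot{\hat G}=-\hat g^2\big[\hat G^2+\hat G_{XY}(k)\hat G_{XY}(-k)\big]+O(\eta^{-1-\varepsilon}).\tag{4.3}$$

Using $\eta$ as the parameter, the first equation gives

$$-\eta\,\frac{dy}{d\eta}\le\theta y+C\eta^{-\varepsilon},\qquad \theta=\frac{\eta y}{\bar m}.$$

By Lemma 1(iv) and the bound on $m-\bar m$, we have $\theta\le\theta_0<1$ if $\tau_0$ and $\eta_0$ are small. Integrating down from $\tau_0$ gives $y\lesssim\eta^{-\theta_1}$ with $\theta_1<1$. So $\theta\to0$ as $\eta\to0$, and a second integration gives $y\lesssim\eta^{-\varepsilon}$.

By (3.3) and (3.4) the mixed term in (4.3) is then $O(\eta^{-1-\varepsilon})$, and the last claim follows. ∎

In particular $m(h)-m_*\lesssim h^{1-\varepsilon}$. The next lemma is the only place where (2.4) is used.

**Lemma 3.** *In $\mathcal A$, if $|k|\le r$ and $\xi:=r^2/\eta+\eta^{1-\varepsilon}\le1$, then*
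$$1-\hat G(k)/\hat G(0)\lesssim\xi\log^4(e/\xi).\tag{4.4}$$

*Proof.* Since $G\ge0$ and $1-\cos(A+B)\le2(1-\cos A)+2(1-\cos B)$, it is enough to treat $k_0=0$ and $\mathbf k=0$ separately. For $k_0=0$ we apply Bogoliubov's inequality with the density operator. It gives $\hat G(0,\mathbf k)\ge m^2/(\eta m+C\mathbf k^2)$, which is sufficient.

For $\mathbf k=0$, let $P_\tau(\mu',\eta)$ be the pressure of $H(J_\tau,\eta)$ at chemical potential $\mu'$. By (3.7),

$$P_\tau(\mu',\eta)-\tfrac12\bar m^2\tau\le P(\mu',h).$$

At $\mu'=\mu$ the two sides differ by $\frac12\int_0^\tau[(m-\bar m)^2+T]\,d\tau'\lesssim\eta^{2-\varepsilon}$. By convexity,

$$P(\mu\pm\delta,h)\le\tfrac12P(\mu\pm2\delta,0)+\tfrac12P(\mu,2h).$$

Using (2.4) and $\chi(h)\lesssim h^{-\varepsilon}$, we conclude that

$$P_\tau(\mu+\delta,\eta)+P_\tau(\mu-\delta,\eta)-2P_\tau(\mu,\eta)\lesssim\delta^2+\eta^{2-\varepsilon}.\tag{4.5}$$

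Let $F(z)=[W(j)-W(\eta)]/(\beta L^3)$ with $j_\pm=\eta\,e^{\pm z\cos k_0x_0}$. For real $z$ this function is even, and it is convex because the expansion in the occupation basis has positive terms. Thus $F\ge0$.

A gauge transformation turns the source into a time dependent chemical potential $\mu\pm zk_0\sin k_0x_0$. Hölder's inequality for traces and (4.5) then give $F(z)\lesssim\eta\xi$ for real $|z|\le1$. For complex $|z|\le1/3$ we have $|F|\lesssim\eta$, by Lemma 1(i). Finally

$$F''(0)=\tfrac12\eta^2\,[\hat G(0)-\hat G(k)],$$

so (4.4) follows from (3.6). ∎

Define

$$\Delta(k)=\Gamma(k)-\Gamma(0)\ge0,\qquad E_\tau(k)=\int_0^\tau\big(1-\hat g(\mathbf k)^2\big)\,d\tau'\lesssim\mathbf k^2\,\tau^{1-2/\alpha}.$$

The function $E_\tau$ is the kinetic energy that has been removed. We now show that $\Delta+E_\tau$ hardly depends on the point of $\mathcal A$.

**Lemma 4.** *For small $r$ there is a measure $\nu_r\ge0$ such that $N_r(k)=\int(1-\cos k\cdot x)\,\nu_r(dx)$ satisfies $N_r\ge E_{r^{3/2}}$ and*
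$$\Delta(k)+E_\tau(k)=N_r(k)+O(r^{2.2})\tag{4.6}$$
*for all $|k|\le r$ and all $(\tau,\eta)\in\mathcal A$ with $r^{30}\le\eta\le r^{7/4}$.*

*Proof.* Follow the trajectory through $(\tau,\eta)$ up to $\tau_1=r^{3/2}$. There the field is $\eta_1=m_*\tau_1+O(r^{7/4})$. Put $D(k)=\hat G(0)-\hat G(k)$. By Lemma 3, $\Gamma(0)D\lesssim r^{1/2}\log^4(1/r)$ at this point. Hence

$$\Delta=\frac{\Gamma(0)^2D}{1-\Gamma(0)D}=\Gamma(0)^2D+O(r^{2.4}),\qquad \Gamma(0)^2D\lesssim r^2\log^4\frac1r .\tag{4.7}$$

As a function of the field, $D$ is holomorphic and $O(1/\eta_1)$ on a disc of radius $\eta_1/2$. Lemma 3 applies on the interval $[\eta_1,\frac32\eta_1]$. By (3.6), changing $\eta_1$ by $O(r^{7/4})$ therefore changes $\Gamma(0)^2D$ by $O(r^{9/4}\log^6(1/r))$.

We define $N_r=\Gamma(0)^2D+E_{\tau_1}$, evaluated at time $\tau_1$ on the trajectory starting at $h=r^2$. It has the required form because $G\ge0$. We have just shown that (4.6) holds at $\tau_1$ on each of the trajectories considered.

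By (4.1), the derivative of $\Delta+E_\tau$ along a trajectory is $O\big((\eta+\Delta)^2\eta^{-1-\varepsilon}\big)$. We integrate it down from $\tau_1$. As long as $\Delta\le r^{1.9}$, the total change is at most

$$C\big(\eta_1^{2-\varepsilon}+r^{3.8}\eta^{-\varepsilon}\big)\lesssim r^{2.6}.$$

By (4.7), $\Delta$ then stays far below $r^{1.9}$. By continuity the estimate holds down to the given point. ∎

**The phonon singularity.** Let $r$ run over the numbers $2^{-n}$ and put $F_r(p)=N_r(rp)/r^2$ for $|p|\le1$.

Applying (4.6) at the point $(0,r^2)$, on the scales $r$ and $r/2$, gives

$$N_r(k)=N_{r/2}(k)+O(r^{2.2}),\qquad |k|\le r/2 .\tag{4.8}$$

At the point $(0,Kr^2)$, with $K$ a large constant, Lemma 3 gives $\Gamma(k)\le2\Gamma(0)$. Hence $N_r(k)\lesssim r^2$ for $|k|\le r$, and then $N_r(k)\lesssim|k|^2+r^{2.2}$ by iterating (4.8).

Since $\nu_r\ge0$, the function $\sqrt{N_r}$ is subadditive and

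$$N_r(k+k')+N_r(k-k')\le2N_r(k)+2N_r(k').\tag{4.9}$$

The case $k=k'$, combined with (4.8), gives

$$F_r(p)\le F_{r/2}(p)+Cr^{0.2}.\tag{4.10}$$

Thus $F_r$ is bounded, and increasing up to summable errors. It converges to a function $Q$. The convergence is uniform and $Q$ is continuous, by subadditivity and the bound on $N_r$.

By (4.8), $Q(p/2)=Q(p)/4$, and $Q$ satisfies (4.9). Applying (4.9) to the pair $k+k'$, $k-k'$ gives the reverse inequality. So $Q$ satisfies the parallelogram identity and is a quadratic form. By cubic symmetry it is a combination of $p_0^2$ and $\mathbf p^2$.

Both coefficients are positive. For fixed $\mathbf p\ne0$ we have $E_{r^{3/2}}(rp)\ge C^{-1}r^\alpha$, because $\hat g^2\le1/2$ when $s(\tau)$ exceeds a constant times $1/r$. By (4.10),

$$Q(p)\ge F_r(p)-Cr^{0.2}\ge C^{-1}r^{0.05}-Cr^{0.2},$$

which is positive for small $r$. For $\mathbf p=0$ we use $\Gamma\ge C^{-1}k_0^2$, from (3.4), at the point $(0,r^{5/2})$. So $Q$ has the form stated in the Theorem.

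Finally take $r$ comparable to $\max(|k|,\sqrt\eta)$ in (4.6). Uniformly in $\mathcal A$ we obtain

$$\Gamma(k)=\eta/m_*+Q(k)+o(\eta+|k|^2),\qquad\eta\to0,\quad|k|^{20}\le\eta .\tag{4.11}$$

At $\tau=0$ this is part (a).

**The longitudinal susceptibility.** Two derivatives of (3.8) with respect to a uniform field give

$$\dot\chi=-\chi^2-(m-\bar m)\,\partial_\eta\chi-\tfrac12\partial_\eta^2T .$$

By Lemma 2 and (3.6), $|\partial_\eta\chi|\lesssim\eta^{-1-\varepsilon}\log^2(1/\eta)$. Hence the first two terms are integrable, and

$$\chi(h)=\tfrac12\int_0^{\tau_0}\partial_\eta^2T\;d\tau+O(1).\tag{4.12}$$

Fix $(\tau,\eta)$, put $\kappa=\eta^{0.46}$, and let $\Delta$ be evaluated at $(\tau,\eta)$. We claim that, for $\eta'\in[\eta,\frac32\eta]$ and the same $\tau$,

$$T(\eta')=M(\eta')+O(\eta^{1.003}),\qquad M(\eta'):=\int_{|k|\le\kappa}\frac{dk}{(2\pi)^4}\,\frac{\hat g(\mathbf k)^2}{\eta'/m_*+\Delta(k)} .\tag{4.13}$$

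The longitudinal variance in $T$ is $O(\eta^{1.4})$, by (3.5) and Lemma 2. The transverse variance is $\int\hat g^2\hat G\,dk/(2\pi)^4$, and we split this integral into three regions.

- For $|k|\le\kappa$, apply (4.6) at both fields, with $r=\max(|k|,\sqrt\eta)$. The two denominators differ by $O(r^{2.2})$, and by (4.11) both are at least $r^2/C$. The error is $O(\kappa^{2.2})=O(\eta^{1.012})$.
- The region $|k_0|>\kappa/2$ contributes $O(\|g\|_2^2/\kappa)=O(\eta^{3/\alpha-0.46})$, by (3.4). Here $3/\alpha-0.46>1.003$.
- For $|\mathbf k|>\kappa/2$, the function $\hat g$ is smaller than any power of $\eta$, because $1/\alpha>0.46$.

This proves (4.13). Both $T$ and $M$ are holomorphic and bounded for $|\eta'-\eta|\le\eta/2$. So (3.6) gives

$$\partial_\eta^2T=\frac2{m_*^2}\int_{|k|\le\kappa}\frac{dk}{(2\pi)^4}\,\frac{\hat g^2}{(\eta/m_*+\Delta)^3}+o(1/\eta).$$

By (4.11) this is always $O(1/\eta)$, so the range $\tau\le h$ contributes $O(1)$ to (4.12).

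For $\tau\ge h$, the numbers $\tau$ and $\eta$ are comparable. Then $s(\tau)\sqrt\eta\to0$, because $\alpha>2$, and so $\hat g\to1$ on the scale $\sqrt\eta$. By (4.11) and dominated convergence,

$$\partial_\eta^2T=\frac{1+o(1)}{16\pi^2m_*\sqrt{\det Q}}\;\frac1\eta,\qquad\sqrt{\det Q}=\frac{c^3}{b^2}.$$

Since $d\eta=\bar m\,d\tau$ and $\bar m\to m_*$, equation (4.12) gives part (b).

## §5 The limit of zero field.

Let $f_\pm\ge0$ be test functions. Put

$$F_\pm(x)=R^{-3}f_\pm(x/R),\qquad F=F_++F_-,\qquad d=(F_+,-F_-),\qquad\bar d=(F,-F).$$

Then $\|F\|_1\lesssim R$, and $v(d)\le v(\bar d)=G(F,F)$. We follow the trajectory from $h\le R^{-3}$ up to $\tau_1=R^{-9/4}$ and study

$$\Phi_\tau(z)=W(\eta+zd)-W(\eta)-z\,\partial_dW(\eta).$$

At $\tau_1$ the field $\eta_1$ is of order $R^{-9/4}$. By (3.2), for bounded $z$,

$$\Phi_{\tau_1}(z)=-\tfrac12z^2v(d)+O(R^{-1/2}).$$

The source $d$ is $\frac12X(F_+-F_-)+\frac i2Y(F)$. By (3.4) and Lemma 2, the terms of $v(d)$ that contain $X$ tend to zero. For the remaining term we use (4.11) where it applies, and elsewhere $\hat G\le1/\eta_1$ with the rapid decay of $\hat F$. This gives

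$$\Phi_{\tau_1}(z)\longrightarrow-\frac{z^2}8\int\frac{dk}{(2\pi)^4}\,\frac{|\hat f_++\hat f_-|^2}{Q(k)} .\tag{5.1}$$

It remains to show that $\Phi_\tau$ hardly changes between $\tau_1$ and $0$. Let $V$ be $2$ plus the limit of $v(\bar d)$ at $\tau_1$, and put $z_0=\frac12V^{-1/2}$. Suppose that $v(\bar d)\le V$ on the interval $[\tau,\tau_1]$.

Let $\gamma(x)$ be the transverse covariance between $Y(F)$ and $Y(g_{\mathbf x})$ at time $x_0$. By the Schwarz inequality, (3.10) and (3.3),

$$0\le\gamma(x)\lesssim\eta^{(1-\varepsilon)/2},\qquad\int dx\,\gamma(x)\lesssim R/\eta .$$

Let $e$ be one of the three directions in (3.9), and let $j=\eta+zd$ with $z$ real and $|z|\le z_0$. Lemma 1(ii) gives

$$p_j(d,e)\le4\gamma,\qquad|\partial_zv_j(e)|\le8\gamma\sqrt{v_j(e)} .$$

Hence $v_j(e)\lesssim\eta^{1-\varepsilon}$, and $v_j(e)$ differs from its value at $z=0$ by $O(\gamma\,\eta^{(1-\varepsilon)/2})$. Also $g*\langle X\rangle_j-m$ and $g*\langle Y\rangle_j$ are $O(\gamma)$. Inserting these bounds in (3.8), we find

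$$\Big|\frac d{d\tau}\big[W(\eta+zd)-W(\eta)\big]\Big|\lesssim R\,\eta^{-(1+\varepsilon)/2}.$$

The linear term of $\Phi_\tau$ varies by $O(R\,\eta_1^{1-\varepsilon})$, by Lemma 2. Therefore

$$|\Phi_\tau(z)-\Phi_{\tau_1}(z)|\lesssim R\,\eta_1^{(1-\varepsilon)/2}\lesssim R^{-0.08},\tag{5.2}$$

uniformly in $h$.

The same bound holds with $\bar d$ in place of $d$. Combined with the last inequality of Lemma 1(ii) at $z=z_0$, it gives $v(\bar d)\le V-1$ on $[\tau,\tau_1]$ for large $R$. By continuity the assumption $v(\bar d)\le V$ holds down to $\tau=0$, and so does (5.2).

By Lemma 1(ii), $\Phi_0$ is holomorphic and uniformly bounded for $|z|\le z_0$. By (5.1), (5.2) and Vitali's theorem, the cumulants of $\psi_R^-(f_+)-\psi_R^+(f_-)$ converge to those of $\frac i2\varphi(f_++f_-)$. Polarization extends this to all joint cumulants and all test functions. This proves part (c). ∎

## Appendix 1: Consequences of the Heilmann–Lieb theorem.

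The theorem of [HL] states that a monomer-dimer partition function with non-negative dimer weights does not vanish when all monomer weights have positive real part.

Discretize time with step $\delta$. To each site and time attach an arrival vertex and a departure vertex.

- Join these two vertices by a dimer of weight $1$, which represents an empty site.
- Join the departure vertex at $\mathbf x$ to the next arrival vertex at $\mathbf y$. The weight is $e^{\delta\mu}$ if $\mathbf x=\mathbf y$, and $2\delta J(\mathbf x-\mathbf y)$ otherwise.
- Give departure monomers the weight $\delta j_+$ and arrival monomers the weight $\delta j_-$.

Up to a constant factor, the partition function converges to (3.1) as $\delta\to0$. Sources concentrated at one time are obtained by a further limit. By Hurwitz's theorem the absence of zeros passes to these limits.

**Proof of (i).** The partition function is affine in each monomer weight. Hence the expectation of one field has non-negative real part when $\mathrm{Re}\,j_\pm>0$. Inserting a field deletes a vertex from the graph, so the same is true of the ratio between the expectation of two fields and that of one of them.

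Apply Harnack's inequality on the disc $\eta+z(j-\eta)$, $|z|<2$. At $z=1$, each of the two factors is bounded by three times its value at $z=0$. At $z=0$ the expectations are at most $1$. Cauchy's estimate then gives (3.2).

**Proof of (ii).** The function $e^W$ is invariant under $(j_+,j_-)\to(\zeta j_+,j_-/\zeta)$. So it has no zeros for $\mathrm{Im}\,j_+>0>\mathrm{Im}\,j_-$, and there $\mathrm{Im}\,\partial_dW\le0$ for $d\in\mathcal C$.

It follows that, for real $j$, the zeros $z_i$ of $e^{W(j+ze)}$ are real. Moreover $-\partial_dW(j+ze)$ maps the upper half plane into its closure. Its Nevanlinna representation gives

$$p_{j+ze}(d,e)=B(d)+\sum_i\frac{r_i(d)}{(z_i-z)^2},\qquad\partial_dv_j(e)=2\sum_i\frac{r_i(d)}{z_i^3}.\tag{A1.1}$$

Here $B$ and $r_i$ are linear in $d$ and non-negative on $\mathcal C$, and $r_i(e)$ is the multiplicity of $z_i$. In particular $|z_i|\ge v^{-1/2}$, and all but the last statement of (ii) follow at once. The last one follows by integrating twice the inequality $v_{j+ze}(e)+v_{j-ze}(e)\ge2v$.

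**Proof of (iii).** Put $\hat\jmath=(j_+,-j_-)$, $e'=(e_+,0)$ and $e''=(0,e_-)$. By gauge invariance, the derivative of $W$ at the point $j+ze$ in the direction $\hat\jmath+z(e'-e'')$ vanishes. Taking residues,

$$r_i(\hat\jmath)=z_i\,[r_i(e'')-r_i(e')]\le|z_i|\,r_i(e).$$

Since $\theta\hat\jmath\pm u\in\mathcal C$, we have $|r_i(u)|\le\theta\,r_i(\hat\jmath)$. Now (A1.1) gives the claim.

**Proof of (iv).** Take the static sources $j_\pm=\eta\,z^{\cos\mathbf k\cdot\mathbf x}$ with $\mathrm{Re}\,z>0$, and put $w(z)=\langle X_0\rangle_j/m$. This function has non-negative real part. For $z>0$ it is real and at most $1/m$, and $w(1)=1$. Hence, for some probability measure $\nu$ on $[0,\infty]$,

$$w(z)=\int\frac{z(1+t^2)}{z^2+t^2}\,\nu(dt),\qquad\frac{\eta\,y(\mathbf k)}m=w'(1)=1-2\sigma,\qquad\sigma=\int\frac{\nu(dt)}{1+t^2}.$$

For $t\ge z>0$ the integrand of $w$ is at least $z/2$, so $w(z)\ge\frac z2[1-\sigma(1+z^2)]$. The choice $z=4/m$ gives $\sigma\ge m^2/34$. ∎

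**The infinite volume limit.** For $\eta$ bounded away from zero, the functions $\hat G(k)$ are equicontinuous, uniformly in $L$ and $\beta$. In $\eta$ and $\tau$ this follows from (i) and (3.8).

In $k$, since $G\ge0$, it is enough to check equicontinuity at $k=0$. Bogoliubov's inequality does this in the spatial directions. A time dependent gauge transformation shows that $m-\eta\hat G(k_0,0)$ is $k_0$ times a correlation of $Y$ with the density. By (i) this correlation is $O(1/\eta)$.

By (3.3) the same equicontinuity holds for $\hat G_{XX}$ and $\hat G_{XY}$. A diagonal argument then gives the sequence used in §2.

## Appendix 2: Proof of the Proposition.

Condition (2.2) is immediate from the definition of $J$. We run the flow of §3 with $s(\tau)=\ell\tau^{-1/\alpha}$ up to $\tau=1$, where no hopping is left. Equation (4.2) is exact and does not use (2.3).

By (3.5), (3.9) and Lemma 1(iii),

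$$|\partial_\eta T|\lesssim\ell^{-3}\,\tau^{3/\alpha}\,\eta^{-3/2},\qquad\eta\ge\bar m\tau .$$

The constants are independent of $\ell$ as long as $h$ and $\mu$ are bounded. Integrating (4.2), we see that the value of $m$ at $\tau=1$ differs from $\bar m$ by $O(\ell^{-3}\bar m^{-3/2})$.

For independent sites $m=\eta\,(\eta^2+\mu^2/4)^{-1/2}$, and here $\eta\ge\bar m$. Therefore

$$\bar m\ge\frac{\bar m}{\sqrt{\bar m^2+\mu^2/4}}-C\ell^{-3}\,\bar m^{-3/2}.\tag{A2.1}$$

Fix $m_0>0$ with $m_0^2+\mu_0^2/4<1$. Since $\sum J=1$, we have $m(h)\ge1-C/h$. So there is $h_1$, independent of $\ell$, with $m(h_1)>m_0$.

For large $\ell$, inequality (A2.1) excludes $m(h)=m_0$ for all $0<h\le h_1$. Since $m(h)$ is continuous for $h>0$, it follows that $m_*\ge m_0$. ∎

## References.

[B] Benfatto, G.: *Renormalization group approach to zero temperature Bose condensation*, talk at the workshop "Constructive results in Field Theory, Statistical Mechanics and Condensed Matter Physics", Palaiseau, 1994.

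[BBD] Bauerschmidt, R., Bodineau, T., Dagallier, B.: *Stochastic dynamics and the Polchinski equation: an introduction*, Probability Surveys **21**, 2024.

[BBL] Borcea, J., Brändén, P., Liggett, T.M.: *Negative dependence and the geometry of polynomials*, Journal of the American Mathematical Society **22**, 521, 2009.

[BFKT] Balaban, T., Feldman, J., Knörrer, H., Trubowitz, E.: *Complex bosonic many-body models: overview of the small field parabolic flow*, arXiv:1609.00968.

[BGLW] Bravyi, S., Gosset, D., Liu, Y., Wong, B.: *Efficient quantum algorithm for Heisenberg spin systems*, arXiv:2607.14401.

[C] Cenatiempo, S.: *Low dimensional interacting bosons*, arXiv:1211.3772.

[DLS] Dyson, F.J., Lieb, E.H., Simon, B.: *Phase transitions in quantum spin systems with isotropic and nonisotropic interactions*, Journal of Statistical Physics **18**, 335, 1978.

[DN] Dunlop, F., Newman, C.M.: *Multicomponent field theories and classical rotators*, Communications in Mathematical Physics **44**, 223, 1975.

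[Gu] Güler, O.: *Hyperbolic polynomials and interior point methods for convex programming*, Mathematics of Operations Research **22**, 350, 1997.

[HL] Heilmann, O.J., Lieb, E.H.: *Theory of monomer-dimer systems*, Communications in Mathematical Physics **25**, 190, 1972.

[IS] Iagolnitzer, D., Souillard, B.: *Lee–Yang theory and normal fluctuations*, Physical Review B **19**, 1515, 1979.

[KLS] Kennedy, T., Lieb, E.H., Shastry, B.S.: *The XY model has long-range order for all spins and all dimensions greater than one*, Physical Review Letters **61**, 2582, 1988.

[LP] Lebowitz, J.L., Penrose, O.: *Divergent susceptibility of isotropic ferromagnets*, Physical Review Letters **35**, 549, 1975.

[N] Newman, C.M.: *Inequalities for Ising models and field theories which obey the Lee–Yang theorem*, Communications in Mathematical Physics **41**, 1, 1975.

[NN] Nepomnyashchii, Yu.A., Nepomnyashchii, A.A.: *Infrared divergence in field theory of a Bose system with a condensate*, Soviet Physics JETP **48**, 493, 1978.

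[O] OpenAI: *Ground-state condensation in the dilute hard-sphere gas*, preprint, 2026.

[P] Polchinski, J.: *Renormalization and effective Lagrangians*, Nuclear Physics B **231**, 269, 1984.

[PCDS] Pistolesi, F., Castellani, C., Di Castro, C., Strinati, G.C.: *Renormalization group approach to the infrared behavior of a zero-temperature Bose system*, Physical Review B **69**, 024513, 2004.

[PS] Popov, V.N., Seredniakov, A.V.: *Low-frequency asymptotic form of the self-energy parts of a superfluid Bose system at T=0*, Soviet Physics JETP **50**, 193, 1979.

[RT] Rayudu, C., Takahashi, J.: *Spectral gap of Lee-Yang Hamiltonians*, arXiv:2607.10765.

[SF] Suzuki, M., Fisher, M.E.: *Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models*, Journal of Mathematical Physics **12**, 235, 1971.
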